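\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[round]{natbib}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\E}{\mathbb E}
\newcommand{\p}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cS}{\mathcal S}
\newcommand{\cL}{\mathcal L}
\newcommand{\Rup}{\R^4_\uparrow}
\newcommand{\eqd}{\stackrel{d}{=}}

\title{The directed landscape by exchanging drifts}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a short proof that Brownian last passage percolation converges to the
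directed landscape. Two blocks of Brownian motions with different drifts
approximate the limit at different resolutions. Exchanging the blocks couples
the two approximations so that their difference is quasi-convex, and this
forces all subsequential limits to agree. The inputs are Burke's theorem and
two tail bounds. The Airy line ensemble plays no part in the construction; a
final section recovers the description of the Airy sheet in terms of it.
\end{abstract}

\tableofcontents

\section{Introduction}

An \textbf{environment} is a family $f=(f_i)$ of continuous functions, called
lines, indexed by an interval of integers. We draw line $i$ above line $i+1$.
A \textbf{path} $\pi$ from $(x,\ell)$ to $(y,j)$, where $\ell\ge j$, is a
sequence $x=\pi_\ell\le\pi_{\ell-1}\le\dots\le\pi_{j-1}=y$. Its points are
those of the segments $[\pi_i,\pi_{i-1}]\times\{i\}$. The \textbf{last passage
value}
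\[
f[(x,\ell)\to(y,j)]=\max_\pi\sum_{i=j}^\ell\big(f_i(\pi_{i-1})-f_i(\pi_i)\big)
\]
is the greatest length of such a path, or $-\infty$ if there is none.
Maximizers are called \textbf{geodesics}. In Brownian last passage percolation
the environment $B$ consists of independent two-sided standard Brownian
motions.

\citet*{DOV} found the full scaling limit of this model. This paper gives a
simpler proof of their theorem, which we state in two parts. Write
\[
\Rup=\{(x,s;y,t)\in\R^4:s<t\},\qquad
(x,s)_n=(s+2xn^{-1/3},-\lfloor sn\rfloor),
\]
and for a function $S$ on $\R^2$ and $r>0$ let
$S^r(x,y)=r^{1/3}S(r^{-2/3}x,r^{-2/3}y)$.

\begin{theorem}[The scaling limit]\label{T:main}
There are random continuous functions $\cS:\R^2\to\R$ and $\cL:\Rup\to\R$ with
the following properties.
\begin{enumerate}[label=(\alph*)]
\item $\cS$ can be coupled with copies $B^n$ of $B$ so that
\[
B^n[(2xn^{-1/3},n)\to(1+2yn^{-1/3},1)]
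=2\sqrt n+2(y-x)n^{1/6}+n^{-1/6}(\cS+o_n)(x,y),
\]
where for each compact $K\subset\R^2$ there is $c>0$ with
$\E\exp(c\sup_K|o_n|^{3/2})\to1$.
\item The increments $\cL(\cdot,s;\cdot,t)$ over disjoint intervals $(s,t)$
are independent and have the laws of $\cS^{t-s}$. Almost surely,
\begin{equation}\label{E:comp}
\cL(x,r;y,t)=\max_{z\in\R}\big(\cL(x,r;z,s)+\cL(z,s;y,t)\big)
\quad\text{for all $x,y$ and $r<s<t$.}
\end{equation}
These properties determine the law of $\cL$.
\item $\cL$ can be coupled with copies $B^n$ of $B$ so that
\[
B^n[(x,s)_n\to(y,t)_n]
=2(t-s)\sqrt n+2(y-x)n^{1/6}+n^{-1/6}(\cL+o_n)(x,s;y,t),
\]
where for each compact $K\subset\Rup$ there is $c>0$ with
$\E\exp(c\sup_K|o_n|)\to1$.
\end{enumerate}
\end{theorem}

The second part describes $\cS$ through the parabolic Airy line ensemble
$\cA$, which is recalled in Section~\ref{S:airy}.

\begin{theorem}[The limit is the Airy sheet]\label{T:airy}
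Up to equality in law, $\cS$ is the only random continuous function such that
\begin{enumerate}[label=(\roman*)]
\item $\cS(\cdot+t,\cdot+t)\eqd\cS$ for every $t\in\R$;
\item in some coupling with $\cA$ we have $\cS(0,\cdot)=\cA_1$, and almost
surely, for all rational $x>0,y,z$ and all sufficiently large $k$,
\[
\cA[(-\sqrt{k/(2x)},k)\to(z,1)]-\cA[(-\sqrt{k/(2x)},k)\to(y,1)]
=\cS(x,z)-\cS(x,y).
\]
\end{enumerate}
\end{theorem}

\begin{remark}
Conditions (i) and (ii) are the definition of the \textbf{Airy sheet} in
\citet{DOV}, and (b) is then the definition of the \textbf{directed
landscape}. So the two theorems contain Theorems 1.3 and 1.5 of that paper.
The exponent of $|o_n|$ in (c) is $1$, where the original has $3/4$. We do not
revisit the results there on directed geodesics and sharp moduli of
continuity.
\end{remark}

The difficulty in Theorem~\ref{T:main} is the uniqueness of the limit in (a).
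We compare two values of $n$ directly. After rescaling, the model with $n$
lines is last passage across Brownian motions with drift $-2n^{1/3}$. Place
such a block on top of a block with a smaller value of $n$. By Burke's
theorem, Pitman transforms exchange the two blocks. Looking at the top block
before and after the exchange gives a coupling of the two models.

The key fact is deterministic (Proposition~\ref{P:key}). Take a last passage
profile before the exchange, and subtract one after the exchange. If the two
starting points lie on the correct sides of an auxiliary geodesic, this
difference is quasi-convex: at each point it is at most the larger of its
values at any two surrounding points. In the limit the difference has constant
mean and obeys a law of large numbers in both directions, so it is a
deterministic constant. Comparing $n$ with $2n$ shows that the constant is
zero.

\medskip

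Earlier constructions identify the limit as a function of $\cA$, which was
built by \citet{PS} and \citet{CH} from determinantal formulas. \citet{DOV} do
this by following geodesics deep into the line ensemble, using the estimates
of \citet{DVbulk}. \citet{VW} give a simpler criterion for convergence to the
sheet so described. The simplest previous construction we know is that of
\citet{DS}. They prove a new identity for the Robinson--Schensted--Knuth
correspondence, invoke convergence to $\cA$, and show that a maximizing line
index is tight. Tightness of the sheet and the step from sheet to landscape
are taken from earlier work. A further route, from the KPZ fixed point, is
suggested by \citet{DZ}.

Our proof of Theorem~\ref{T:main} uses only single paths and assumes no limit
theorem, not even convergence to the Tracy--Widom law. Random matrices enter
only through two tail bounds. The uniqueness argument is
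Sections~\ref{S:geometry} and~\ref{S:sheet}. We also include short proofs of
tightness and of the step from sheet to landscape.

The closest work in method is \citet{DVbm}. They use Pitman transforms to
couple Brownian environments of different drifts and, taking the landscape as
given, prove convergence in probability in this coupling. Their use of
disjoint geodesics as a barrier suggested our auxiliary geodesic. They ask for
a construction of the landscape without determinantal formulas, and
Theorem~\ref{T:main} gives one in the sense just described. The idea of
recognizing a last passage profile from its behaviour far away is from
\citet{VW}. Exchanging rows with different parameters is a known tool; see
\citet{BEMSS} for an application to Busemann functions.

\subsection{Outline}

Section~\ref{S:prelim} lists the inputs. Section~\ref{S:geometry} is
deterministic and proves quasi-convexity. Section~\ref{S:tight} proves
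tightness, Section~\ref{S:sheet} constructs $\cS$, and Section~\ref{S:land}
finishes Theorem~\ref{T:main}. Section~\ref{S:airy} proves
Theorem~\ref{T:airy} and is not used elsewhere. No result of \citet{DOV} is
assumed.

\section{Preliminaries}\label{S:prelim}

\subsection{The Pitman transform}

Let $f$ have lines $1,\dots,N$, all defined on $\R$ or all on $[0,\infty)$.
For $i<N$ put $D=f_{i+1}-f_i$ and $M(u)=\sup_{v\le u}D(v)$. When $M$ is
finite, the \textbf{Pitman transform} at $i$ is the environment $f'$ with
\[
f'_i=f_i+M,\qquad f'_{i+1}=f_{i+1}-M,
\]
and the other lines unchanged. Versions of the next identity appear in
\citet{NY}, \citet{BBO} and \citet{DOV}.

\begin{lemma}\label{L:iso}
For all $x\le y$ we have $f'[(x,i+1)\to(y,i)]=f[(x,i+1)\to(y,i)]$.
Consequently $f'[p\to(y,1)]=f[p\to(y,1)]$ whenever $p$ is not on line $i$.
\end{lemma}

\begin{proof}
The value in $f$ is $f_i(y)-f_{i+1}(x)+\max_{[x,y]}D$, so the claim is that
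\[
\max_{[x,y]}(D-2M)=\max_{[x,y]}D-M(x)-M(y).
\]
This is clear if $M(x)=M(y)$. Otherwise $\max_{[x,y]}D=M(y)$, while
$D-2M\le-M(x)$ on $[x,y]$, with equality at the first time in $[x,y]$ when
$D=M(x)$. For the second statement, optimize over $\pi_i$ with the other
coordinates of the path fixed. If $p$ is above line $i$ there is nothing to
prove.
\end{proof}

\begin{theorem}[Burke's theorem; \citealp{HW,OY1}]\label{T:burke}
Let $f_i,f_{i+1}$ be independent Brownian motions on $\R$ with equal variance,
where $f_{i+1}$ has the strictly larger drift. Then, up to additive constants,
$f'_i,f'_{i+1}$ are independent Brownian motions with that variance and with
the two drifts interchanged.
\end{theorem}

\subsection{Two tail bounds}

\citet{OY2} showed that a fixed sequence of Pitman transforms on $[0,\infty)$
takes $(B_1,\dots,B_n)$ to $n$ nonintersecting Brownian motions
$W_1\ge\dots\ge W_n$ started at $0$. The $W$-length of a path from line $n$ to
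line $1$ is
\begin{equation}\label{E:gaps}
W_1(\pi_0)-W_n(\pi_n)-\sum_{i=1}^{n-1}(W_i-W_{i+1})(\pi_i),
\end{equation}
so Lemma~\ref{L:iso} gives $B[(0,n)\to(y,1)]=W_1(y)$. The variable $W_1(1)$ is
the top eigenvalue of a GUE matrix. With universal $C,c>0$, for all $n$, all
$v>0$ and all $0\le x<y$,
\begin{gather}
\p\big(|W_1(1)-2\sqrt n|>vn^{-1/6}\big)\le Ce^{-cv^{3/2}},\label{E:one}\\
\p\big(|F-\E F|>v\sqrt{y-x}\big)\le2e^{-v^2/2}
\quad\text{for }F=W[(x,\ell)\to(y,j)],\ \ell\ge j.\label{E:two}
\end{gather}
Until Section~\ref{S:airy} we need \eqref{E:two} only for $F=W_1(y)-W_1(x)$.

Bound \eqref{E:two} is Gaussian concentration. It applies by the contraction
theorem of \citet{Caf}, because the finite-dimensional laws of $W$ have
log-concave densities with respect to those of $B$, an observation of
\citet{Wu}. Indeed, the density is a constant times two Vandermonde products
on the Weyl chamber times nonintersection probabilities of Brownian bridges,
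and the latter are log-concave by Pr\'ekopa's theorem. Bound \eqref{E:one} is
due to \citet{LR} for $v\le n^{2/3}$, and then follows from \eqref{E:two} for
larger $v$.

\subsection{Chaining and notation}

The letter $\xi$ denotes a nonnegative random variable with
$\p(\xi>v)\le Ce^{-cv}$ for all $v$. Both $\xi$ and the constants $C,c>0$ may
change at each occurrence. The constants may depend on a compact set under
discussion, but never on $n$.

We use chaining in the following standard form; see \citet{GRR}. If a
continuous process $Y$ on a box satisfies
$\p(|Y(u)-Y(u')|>v|u-u'|^\alpha)\le Ce^{-cv^\beta}$ for all $u,u',v$, then its
$\alpha/2$-H\"older seminorm has a tail bound $C'e^{-c'v^\beta}$. Here $C',c'$
depend only on $C,c,\alpha,\beta$ and the box.

\begin{lemma}\label{L:cone}
Let $Y$ be a continuous process on an interval, with
$\p(|Y(u)-Y(u')|>v|u-u'|^{1/2})\le2e^{-v^2/4}$ for all $u,u'$ and $v>0$. Fix
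$u_0$ and $\lambda>0$. Then, with universal constants,
\[
|Y(u)-Y(u_0)|\le\lambda|u-u_0|+\xi/\lambda\qquad\text{for all }u.
\]
\end{lemma}

\begin{proof}
Rescale so that $\lambda=1$, and let $v\ge1$. By chaining and scaling, the
oscillation of $Y$ on $\{|u-u_0|\le2^jv\}$ exceeds $2^{j-1}v$ with probability
at most $Ce^{-c2^jv}$. Sum over $j\ge0$.
\end{proof}

\section{Geodesics under the Pitman transform}\label{S:geometry}

In this section we write $f[p\to y]$ for $f[p\to(y,1)]$. A point $(u,i)$ is
\textbf{right of} a path $\gamma$ if $\gamma$ visits line $i$ and
$u\ge\gamma_i$. This includes the points of $\gamma$. A function $g$ is
\textbf{quasi-convex} if $g(y_2)\le\max(g(y_1),g(y_3))$ whenever
$y_1<y_2<y_3$. Our goal is the following.

\begin{prop}\label{P:key}
Let $f'$ be obtained from $f$ by finitely many Pitman transforms, and let
$\gamma$ be an $f$-geodesic from $(x_0,N)$ to $(y_0,1)$. There is an
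$f'$-geodesic $\gamma'$ with the same endpoints and the following property. If
$p$ is right of $\gamma$, and $q=(u,m)$ satisfies $u\le\gamma'_m$, then
\[
y\mapsto f[p\to y]-f'[q\to y]\quad\text{is quasi-convex on }[u,y_0].
\]
\end{prop}

We start with three familiar consequences of planarity.

\begin{lemma}\label{L:planar}
\begin{enumerate}[label=(\alph*),nosep]
\item Let $\pi,\gamma$ be paths ending on line $1$. If $\pi$ starts right of
$\gamma$ and $\pi_0\le\gamma_0$, then they share a point.
\item If geodesics from $p$ to $q$ and from $p'$ to $q'$ share a point, then
\[
f[p\to q]+f[p'\to q']\le f[p\to q']+f[p'\to q].
\]
\item Let $\gamma$ be a geodesic from $(x,\ell)$ to $(y,1)$, and let $x'\le x$
and $x'\le y'\le y$. Then some geodesic $\pi$ from $(x',\ell)$ to $(y',1)$ has
$\pi_i\le\gamma_i$ for all $i$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), take the least $j\ge1$ with $\pi_j\ge\gamma_j$. Then $(\pi_j,j)$ is on
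both paths. For (b), switch paths at the common point. For (c), take any
geodesic $\pi$. The coordinatewise minimum and maximum of $\pi,\gamma$ have
the endpoints of $\pi$ and $\gamma$ respectively, and the same total length.
So both are geodesics.
\end{proof}

Let $\gamma$ be a path ending at $(y_0,1)$. Say that a function $g$ is
\textbf{generated by} $(f,\gamma)$ if
\[
g(y)=\sup_{p\in\gamma}\big(h(p)+f[p\to y]\big)\qquad\text{for all }y\le y_0,
\]
for some $h:\gamma\to[-\infty,\infty)$ that is bounded above. By
Lemma~\ref{L:planar}(a),
\begin{equation}\label{E:gen}
\text{if $p$ is right of $\gamma$, then $f[p\to\cdot]$ is generated by
$(f,\gamma)$,}
\end{equation}
with $h(p')=f[p\to p']$. Being generated by a geodesic survives a Pitman
transform.

\begin{lemma}\label{L:gen}
Let $f'$ be the Pitman transform of $f$ at $i$, and let $\gamma$ be an
$f$-geodesic from $(x_0,N)$ to $(y_0,1)$. There is an $f'$-geodesic $\gamma'$
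with the same endpoints such that every function generated by $(f,\gamma)$ is
generated by $(f',\gamma')$.
\end{lemma}

\begin{proof}
The time $\gamma_i$ maximizes $D$ on $[\gamma_{i+1},\gamma_{i-1}]$. Hence $M$
is constant on $[\gamma_i,\gamma_{i-1}]$, and $f'_{i+1}-f'_i=D-2M$ attains its
maximum over $[\gamma_{i+1},\gamma_{i-1}]$ at some time
$\gamma'_i\le\gamma_i$. Set $\gamma'_j=\gamma_j$ for $j\ne i$. By
Lemma~\ref{L:iso}, $\gamma'$ is an $f'$-geodesic. Every point of $\gamma$ is
right of $\gamma'$, so by \eqref{E:gen} it is enough to show that
\[
f[p\to y]=f'[p\to y]\qquad\text{for }p\in\gamma,\ y\le y_0.
\]
If $p$ is not on line $i$, this is Lemma~\ref{L:iso}. If it is, then $p$ lies
on both $\gamma$ and $\gamma'$. By Lemma~\ref{L:planar}(c), each side is then
a maximum over paths that leave line $i$ by time $\gamma_{i-1}$. Such paths
have the same length in $f$ and $f'$, since $M$ is constant on
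$[\gamma_i,\gamma_{i-1}]$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:key}]
Iterate Lemma~\ref{L:gen} to get $\gamma'$. By \eqref{E:gen}, the function
$f[p\to\cdot]$ is generated by $(f',\gamma')$. Suprema of quasi-convex
functions are quasi-convex, so it suffices to treat
$g(y)=f'[p'\to y]-f'[q\to y]$ for $p'\in\gamma'$.

Let $u\le y_1<y_2<y_3\le y_0$ with $g(y_2)>-\infty$. In $f'$, take a geodesic
$\sigma$ from $p'$ to $y_2$ and geodesics $\pi^1,\pi^3$ from $q$ to $y_1,y_3$.
By Lemma~\ref{L:planar}(c) we may assume $\pi^3_i\le\gamma'_i$ for $i\le m$.
If $p'$ is on one of the lines $1,\dots,m$, then it is right of $\pi^3$.
Otherwise, either $(\sigma_m,m)$ is right of $\pi^3$ or $q$ is right of
$\sigma$. In each case Lemma~\ref{L:planar}(a) shows that $\sigma$ meets
$\pi^j$ for some $j\in\{1,3\}$. Then $g(y_2)\le g(y_j)$ by
Lemma~\ref{L:planar}(b).
\end{proof}

\section{Tightness}\label{S:tight}

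Put $a=n^{1/3}$ and $f_i(u)=n^{1/6}B_i(2u/a)-2au$. These are Brownian motions
with variance $2$ and drift $-2a$. For $s<t$ in $n^{-1}\Z$ define
\[
L_n(x,s;y,t)=f[(x+as/2,-ns-1)\to(y+at/2,-nt)]-a^2(t-s),
\]
and let $S_n=L_n(\cdot,0;\cdot,1)$. After relabelling lines, $S_n$ is the
function $\cS+o_n$ of Theorem~\ref{T:main}(a). At these lattice times, $L_n$
satisfies \eqref{E:comp} and has independent increments. Its law is invariant
under translations, and under the \textbf{flip}
$(x,s;y,t)\mapsto(-y,-t;-x,-s)$, which rotates the environment by a half turn.

Extend $L_n$ to other times by linear interpolation in $s$ and $t$. On any
compact subset of $\Rup$ it is finite and continuous for large $n$. All claims
about compact sets refer to such $n$, and convergence of functions is uniform
on compact sets.

Brownian scaling has two consequences. First, if $f$ has variance $2$ and
drift $-2b$ for any $b>0$, and $r=m/b^3$, then as functions of $(x,y)$,
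\begin{equation}\label{E:scale}
f[(x,m)\to(y+rb/2,1)]-rb^2\eqd S_m^r(x,y).
\end{equation}
In particular $L_n(\cdot,s;\cdot,s+r)\eqd S_{nr}^r$ at lattice times. Second,
for $y>-a/2$ let $\rho=\sqrt{1+2y/a}$, and let $L_{n,y}$ be the copy of $L_n$
built from $B(\rho^2\,\cdot)/\rho$. Then
\begin{equation}\label{E:dilate}
S_n(0,y)=\rho\,L_{n,y}(0,0;0,1)-\frac{4y^2}{(1+\rho)^2}.
\end{equation}

The means $\mu_n=\E S_n(0,0)$ are bounded by \eqref{E:one}. Since $\E W_1(y)$
is a nonnegative multiple of $\sqrt y$,
\begin{equation}\label{E:mean}
\E S_n(0,y)\text{ is concave in $y$, and }\E S_n(0,y)-\mu_n\to-y^2.
\end{equation}
By \eqref{E:two} and the flip, $L_n-\E L_n$ satisfies the hypothesis of
Lemma~\ref{L:cone} in each spatial variable, for any lattice times. Also
$(1+\rho)^2\le4(1+|y|)$, so \eqref{E:dilate} gives
$\E S_n(0,y)\le C-3|y|/4$. Lemma~\ref{L:cone} now shows that for every
$n\ge1$,
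\begin{equation}\label{E:decay}
S_n(0,y)\le\xi-|y|/2\qquad\text{for all }y.
\end{equation}

\begin{lemma}\label{L:tight}
The sequence $L_n$ is tight. For compact $K\subset\Rup$ we have
$\sup_K|L_n|\le\xi$. For compact $K\subset\R^2$ we have
$\p(\sup_K|S_n|>v)\le Ce^{-cv^{3/2}}$.
\end{lemma}

\begin{proof}
By \eqref{E:scale} and \eqref{E:mean}, $\E L_n$ is uniformly Lipschitz in
space on compact sets. So spatial increments over distance $\delta$ have
Gaussian tails on the scale $\delta^{1/2}$. With \eqref{E:one} and chaining,
this proves the claim about $S_n$.

Fix $(x,s;y,t)\in K$ with lattice times, and a small $r\in n^{-1}\N$. By
concavity of the mean and Lemma~\ref{L:cone}, and then by \eqref{E:scale},
\eqref{E:decay} and the flip, for all $z$ we have
\begin{align*}
L_n(x,s;z,t)-L_n(x,s;y,t)&\le r^{1/3}\xi+(C+r^{-1/3}/4)|z-y|,\\
L_n(z,t;y,t+r)&\le r^{1/3}\xi-r^{-1/3}|z-y|/2.
\end{align*}
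Add these and maximize over $z$. If $r^{-1/3}\ge4C$, this gives the upper
bound in
\begin{equation}\label{E:time}
|L_n(x,s;y,t+r)-L_n(x,s;y,t)|\le r^{1/3}\xi.
\end{equation}
For the lower bound, the difference is at least
$L_n(y,t;y,t+r)\eqd r^{1/3}S_{nr}(0,0)$. The flip gives the same estimate in
$s$, and linear interpolation preserves both. Chaining on finitely many small
boxes, with \eqref{E:one} and \eqref{E:dilate} at one point of each, completes
the proof.
\end{proof}

Call $(z,s)$ an \textbf{intermediate point} of $(p;q)$ if all three times are
in $n^{-1}\Z$ and $L_n(p;q)=L_n(p;z,s)+L_n(z,s;q)$.

\begin{lemma}\label{L:confine}
For compact $K\subset\Rup$, the supremum of $|z|$ over all intermediate points
$(z,s)$ of all $(p;q)\in K$ is at most $\xi$.
\end{lemma}

\begin{proof}
Choose integers $s_0,s_1$ so that all times in $K$ lie in $[s_0+1,s_1-1]$. For
an intermediate point, the inequality $\ge$ in \eqref{E:comp} gives
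\begin{multline*}
L_n(0,s_0;p)+L_n(p;q)+L_n(q;0,s_1)\\
\le L_n(0,s_0;z,s_1)+L_n(z,s_0;0,s_1)-L_n(z,s;z,s_1)-L_n(z,s_0;z,s).
\end{multline*}
The left side is at least $-\xi$ throughout $K$, by Lemma~\ref{L:tight}. The
first two terms on the right sum to at most $\xi-c|z|$ for all $z$, by
\eqref{E:decay}. For the last two, use translation invariance,
Lemma~\ref{L:tight} and a union bound over unit intervals of $z$. They
contribute at most $\xi+c|z|/2$, simultaneously for all $z$ and $s$.
\end{proof}

\begin{corollary}\label{C:comp}
Every subsequential limit in law of $L_n$ has independent increments and
almost surely satisfies \eqref{E:comp}.
\end{corollary}

\begin{proof}
Round all times down to the lattice. Independence and the inequality $\ge$
pass to the limit. Along a further subsequence, use Skorokhod's theorem to
make $L_n$ converge almost surely, together with the suprema in
Lemma~\ref{L:confine} for a sequence of compact sets exhausting $\Rup$. Then
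for all $x,y,r,s,t$ the prelimiting maximizers are bounded, and any limit
point of them gives equality.
\end{proof}

\section{Constructing the sheet}\label{S:sheet}

Call a subsequential limit in law of $S_n$ a \textbf{limit sheet}. In this
section we show that there is only one.

\begin{theorem}\label{T:sheet}
The sequence $S_n$ converges in law.
\end{theorem}

The main step is the exchange of blocks described in the introduction.

\begin{prop}\label{P:couple}
Any two limit sheets $S,S'$ can be coupled so that almost surely
$S(x,\cdot)-S'(x,\cdot)$ is quasi-convex on $\R$ for every $x$.
\end{prop}

\begin{proof}
Fix $\tau\in(0,1)$. Let $n,m\to\infty$ along subsequences giving $S$ and $S'$,
paired so that $a=n^{1/3}$ exceeds $b=(m/\tau)^{1/3}$. Let $f$ consist of
$N=n+m$ independent Brownian motions of variance $2$, the top $n$ with drift
$-2a$ and the bottom $m$ with drift $-2b$. By Theorem~\ref{T:burke}, a
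sequence of $nm$ Pitman transforms gives an environment $f'$ of independent
Brownian motions, the top $m$ with drift $-2b$ and the bottom $n$ with drift
$-2a$. By \eqref{E:scale},
\begin{align*}
X(x,y)&=f[(x-a/2,n)\to(y,1)]-a^2,\\
X'(x,y)&=f'[(x-\tau b/2,m)\to(y,1)]-\tau b^2
\end{align*}
are copies of $S_n$ and $S_m^\tau$.

Fix $R>T>0$. Let $\gamma$ be an $f$-geodesic from $(-R-a/2-\tau b/2,N)$ to
$(R,1)$, and let $\gamma'$ be given by Proposition~\ref{P:key}. In rescaled
coordinates, these paths enter their top blocks at
\[
Z=\gamma_n+a/2,\qquad Z'=\gamma'_m+\tau b/2.
\]
If $Z\le-T$, $Z'\ge T$ and $m$ is large, the proposition shows that
\begin{equation}\label{E:qc}
X(x,\cdot)-X'(x,\cdot)\text{ is quasi-convex on $[-T,T]$ for all }|x|\le T.
\end{equation}

The point $Z$ maximizes $F(z)=Y(-R,z)+X(z,R)$, where $Y$ is the copy of
$S^\tau_m$ given by the bottom block of $f$. By \eqref{E:mean}, $\E F$ is
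concave and
\[
\E F(z)-\E F(z_0)\to-(1+1/\tau)(z-z_0)^2,
\qquad\text{where }z_0=-R\,\frac{1-\tau}{1+\tau}.
\]
So for large $n,m$ we have $\E F(z)-\E F(z_0)\le-|z-z_0|$ whenever
$|z-z_0|\ge1$. Apply Lemma~\ref{L:cone} with $\lambda=1/4$ to each of the two
centered summands of $F$. It follows that every maximizer of $F$ is within
$1+\xi$ of $z_0$, with constants that do not depend on $R$. In $f'$ the blocks
come in the opposite order, and the same argument gives $|Z'+z_0|\le1+\xi$.

Since $\tau<1$, we have $z_0\to-\infty$ as $R\to\infty$. The event
\eqref{E:qc} does not involve $R$, so its probability tends to $1$.
Quasi-convexity is a closed condition, and $T$ is arbitrary. Hence any joint
subsequential limit of $(X,X')$ is a coupling of $S$ and $(S')^\tau$ with the
required property. Take a further subsequential limit as $\tau\uparrow1$.
\end{proof}

We also need a law of large numbers. Its proof is at the end of the section.

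\begin{lemma}\label{L:lln}
For any limit sheet $S$, any $x,y$ and either choice of sign,
\[
\frac1k\sum_{j=1}^k\big(S(x,y\pm j)+(y\pm j-x)^2\big)\to\E S(0,0)
\quad\text{in probability.}
\]
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{T:sheet}]
Couple two limit sheets as in Proposition~\ref{P:couple}, fix $x$, and put
$\Delta(y)=S(x,y)-S'(x,y)$. By \eqref{E:dilate} and translation invariance,
$\E\Delta(y)=\delta:=\E S(0,0)-\E S'(0,0)$ for all $y$. Quasi-convexity gives
\[
\Delta(y)\le\max_\pm\ \min_{1\le j\le k}\Delta(y\pm j)
\le\max_\pm\ \frac1k\sum_{j=1}^k\Delta(y\pm j).
\]
By Lemma~\ref{L:lln}, $\Delta(y)\le\delta$ almost surely. As $\delta$ is its
mean, $\Delta(y)=\delta$ almost surely. By continuity $S=S'+\delta$. Thus
there is a random function $S^*$ such that every limit sheet has the law of
$S^*+\mu$, where $\mu$ is the corresponding limit of $\mu_n$.

It remains to show that the bounded sequence $\mu_n$ has only one limit point.
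Let $\kappa=\E\max_z(S^*(0,z)+S^{**}(z,0))$, where $S^{**}$ is an independent
copy of $S^*$. Suppose that $\mu_n\to\mu$ along a subsequence. Since
$L_n(0,0;0,2)\eqd2^{1/3}S_{2n}(0,0)$, Corollary~\ref{C:comp} and uniform
integrability give $2^{1/3}\mu_{2n}\to2\mu+\kappa$ along it. So the map
$\mu\mapsto2^{-1/3}(2\mu+\kappa)$ sends the set of limit points into itself.
It multiplies diameters by $2^{2/3}$, so this set is a single point.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{L:lln}]
We may take $x=0$. By \eqref{E:dilate}, $S(0,y)+y^2\eqd S(0,0)$. So it is
enough to show that for all small $\epsilon>0$ and all $y\neq y'$,
\begin{equation}\label{E:cov}
|\operatorname{Cov}(S(0,y),S(0,y'))|\le C\epsilon^{1/3}+Ce^{-c\epsilon|y-y'|}.
\end{equation}
The reason is that after time $\epsilon$ the two geodesics stay in disjoint
tubes.

Let $V_y=L_{n,y}(0,\lceil\epsilon n\rceil/n;0,1)$. By \eqref{E:dilate} and the
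flipped form of \eqref{E:time}, $V_y$ is within $C\epsilon^{1/3}+o(1)$ of
$S_n(0,y)+y^2$ in $L^2$. A point $(z,s)$ in the coordinates of $L_{n,y}$
corresponds to the argument
\[
\rho^2(s+2z/a)=s+2(ys+\rho^2z)/a
\]
of the Brownian motions $B$, and $\rho\to1$. Define $\tilde V_y$ like $V_y$,
using only paths whose changes of line all occur at points with
$|z|\le\epsilon|y-y'|/3$. Define $\tilde V_{y'}$ in the same way. For large
$n$ they depend on increments of each $B_i$ over disjoint intervals, so they
are independent.

By Lemma~\ref{L:confine}, $(V_y,V_{y'})=(\tilde V_y,\tilde V_{y'})$ outside an
event of probability $\eta\le Ce^{-c\epsilon|y-y'|}$. So the law of
$(V_y,V_{y'})$ is within $3\eta$ of the product of its marginals in total
variation. Fourth moments are bounded, hence
$|\operatorname{Cov}(V_y,V_{y'})|\le C\sqrt\eta$. Let $n\to\infty$ to get
\eqref{E:cov}.
\end{proof}

\section{From the sheet to the landscape}\label{S:land}

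\begin{proof}[Proof of Theorem~\ref{T:main}]
Let $\cS$ be the limit of $S_n$, and let $\cL$ be a subsequential limit of
$L_n$. By \eqref{E:scale}, Theorem~\ref{T:sheet} and Corollary~\ref{C:comp},
$\cL$ has the properties in (b). Given times $t_0<\dots<t_k$, these properties
express all increments between them through $k$ independent rescaled copies of
$\cS$. So they determine the law of $\cL$, and $L_n\to\cL$ in law.

By Skorokhod's theorem we may assume that $L_n\to\cL$ almost surely. We then
sample $B^n$ from its conditional law given $L_n$. The function $\cL+o_n$ in
(c), evaluated at $(x,s;y,t)$, equals $L_n(x',s';y',t')+O(1/a)$, where
\[
s'=\frac{\lfloor ns\rfloor-1}n,\quad t'=\frac{\lfloor nt\rfloor}n,\quad
x'=x+\frac{a(s-s')}2,\quad y'=y+\frac{a(t-t')}2.
\]
These shifts are $O(a^{-2})$, so $\sup_K|o_n|\to0$ almost surely. The tail
bounds of Lemma~\ref{L:tight} pass to $\cL$, so $\exp(c\sup_K|o_n|)$ is
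uniformly integrable for small $c$. This proves (c). The same argument with
the bound for $S_n$ in Lemma~\ref{L:tight} proves (a).
\end{proof}

\section{The Airy line ensemble description}\label{S:airy}

The construction is complete, and we turn to Theorem~\ref{T:airy}. Here we
follow the plan of \citet{DOV} with two shortcuts. Convexity replaces the bulk
estimates of \citet{DVbulk}. A direct comparison of increments, in the spirit
of \citet{WuKPZ} and \citet{ACH}, replaces the analysis of geodesic locations.

We use the following facts from \citet{PS} and \citet{CH}.
\begin{enumerate}[label=(A\arabic*)]
\item The lines $A^n_i(u)=n^{1/6}(W_i(1+2u/a)-2\sqrt n)-2au$ converge jointly
in law to the \textbf{parabolic Airy line ensemble} $\cA_1>\cA_2>\cdots$. The
process $\cA(u)+u^2$ is stationary and invariant under $u\mapsto-u$.
\item Given everything else, finitely many consecutive lines on a bounded
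interval are independent Brownian bridges of variance $2$, conditioned to
avoid each other and the neighbouring lines. The law of the increments of the
top $k$ lines on such an interval is absolutely continuous with respect to
that of independent Brownian motions of variance $2$.
\item The points $\cA_i(0)$ are determinantal with the Airy kernel. So their
intensity $\varrho$ is bounded and integrable near $+\infty$ and satisfies
$\varrho(u)\sim\sqrt{|u|}/\pi$ at $-\infty$, and their two-point intensity is
at most $\varrho(u)\varrho(v)$.
\end{enumerate}

The first lemma is a distributional form of Lemma 5.3 in \citet{DOV}. The
proof condenses theirs.

\begin{lemma}\label{L:reverse}
For $0\le x\le y$ and $k\le n$,
\[
W[(x,n)\to(y,k)]-W_k(y)\eqd W(y-\cdot)[(0,k)\to(x,1)].
\]
\end{lemma}

\begin{proof}
Call paths $\pi^1,\dots,\pi^k$ from line $n$ to line $1$ disjoint if
$\pi^j_{i-1}\le\pi^{j+1}_i$ for all $i,j$. Let $f[\mathbf x\to\mathbf y]$ be
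their greatest total length, given the starting and ending times.

This value is unchanged by a Pitman transform at $i$. Indeed, fix all
coordinates except the $\pi^j_i$. Where two of the intervals
$[\pi^j_{i+1},\pi^j_{i-1}]$ overlap, both lines are used, and $f_i+f_{i+1}$ is
unchanged. Each $\pi^j_i$ ranges freely over the rest of its own interval,
where Lemma~\ref{L:iso} applies. So $B$ and $W$ have the same values. Write
$y^k$ for $k$ copies of $y$. Rotating $B$ on $[0,y]$ by a half turn gives
\begin{equation}\label{E:rot}
W[(0^{k-1},x)\to y^k]-W[0^k\to y^k]\eqd
W[0^k\to(y-x,y^{k-1})]-W[0^k\to y^k].
\end{equation}

We evaluate both sides with \eqref{E:gaps}, noting that the gaps are
nonnegative and vanish at $0$. On the left, disjointness forces $\pi^j_i=y$
for $i<j$. For a path started at $0$ it is optimal to put all other
coordinates at $0$, and this puts no further constraint on the next path. So
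$W[0^k\to y^k]=\sum_{j\le k}W_j(y)$, and the left side of \eqref{E:rot} is the
left side of the lemma.

On the right, $\pi^j_i=y$ is forced for $i\le j-2$, and $\pi^j_i=0$ is optimal
for $i\ge j$. The remaining coordinates $s_j=\pi^j_{j-1}$ range over
$y-x=s_1\le\dots\le s_k\le s_{k+1}:=y$. So the right side of \eqref{E:rot} is
$\max\sum_{j\le k}(W_j(s_j)-W_j(s_{j+1}))$, as required.
\end{proof}

The second lemma is a weak form of Theorem 6.3 in \citet{DOV}. We prove it
after the theorem.

\begin{lemma}\label{L:airylpp}
Let $\ell_k(x)=\cA[(0,k)\to(x,1)]$. For all $x,\epsilon>0$,
\[
\sum_k\p\big(|\ell_k(x)-2\sqrt{2kx}|\ge\epsilon\sqrt k\big)<\infty.
\]
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{T:airy}]
Property (i) and the flip symmetry are inherited from $S_n$. Write
$d(p,q)=A^n[p\to q]$, abbreviate $(y,1)$ to $y$, and let $p_x=(x-a/2,n)$.
Build $S_n$ from $B_1,\dots,B_n$. By Lemma~\ref{L:iso},
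$S_n(x,y)=d(p_x,y)-a^2$ for $x\ge0$, and $S_n(0,\cdot)=A^n_1$. Let $(\cS,\cA)$
be a joint subsequential limit of $(S_n,A^n)$, so that $\cS(0,\cdot)=\cA_1$.

\medskip\noindent\textbf{Step 1: Comparing increments.}
Fix distinct $x,w>0$ and $T>0$. Let $t_k=-\sqrt{k/(2x)}$ and $q_k=(t_k,k)$,
with $k$ so large that $t_k<-T$. By Lemma~\ref{L:reverse} and (A1),
\[
d(p_w,q_k)-a^2-A^n_k(t_k)\eqd A^n(t_k-\cdot)[(0,k)\to(w,1)]
\ \stackrel{d}{\to}\ \ell_k(w)+2t_kw,
\]
and likewise for $x$. The leading terms given by Lemma~\ref{L:airylpp} differ
by
\[
(2\sqrt{2kx}+2t_kx)-(2\sqrt{2kw}+2t_kw)=\sqrt{2k/x}\,(\sqrt x-\sqrt w)^2.
\]
So by Lemmas~\ref{L:airylpp} and~\ref{L:tight}, the events
\[
E_{n,k}=\Big\{d(p_x,q_k)-d(p_w,q_k)>
\max_{|z|\le T}\big(S_n(x,z)-S_n(w,z)\big)\Big\}
\]
satisfy $\sum_k\limsup_n\p(E_{n,k}^c)<\infty$.

Let $y,z\in[-T,T]$ with $(x-w)(z-y)>0$. By Lemma~\ref{L:planar}(a), a geodesic
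from $p_w$ to $z$ meets the concatenation of geodesics from $p_x$ to $q_k$ and
from $q_k$ to $y$. On $E_{n,k}$ it cannot meet the first piece, by
Lemma~\ref{L:planar}(b). So it meets the second, and
\[
S_n(w,z)-S_n(w,y)\le d(q_k,z)-d(q_k,y).
\]
This is a closed condition. Let $n\to\infty$ and apply the Borel--Cantelli
lemma. Almost surely, for all rational $0<w<x<w'$, all $T$ and all large $k$,
we have for $-T\le y<z\le T$ that
\begin{equation}\label{E:sandwich}
\cS(w,z)-\cS(w,y)\le\cA[q_k\to z]-\cA[q_k\to y]\le\cS(w',z)-\cS(w',y).
\end{equation}

\medskip\noindent\textbf{Step 2: The two bounds agree.}
Fix $v_0\in\R$ and $k\ge2$ with $t_k<v_0$. Almost surely
$\cA[q_k\to(v_0,1)]>\cA[q_k\to(v_0,2)]$. Indeed, by (A2) it suffices to check
this for Brownian motions. There the two values are jointly distributed, up to
scale, as the top eigenvalues of a GUE matrix and of a principal minor
\citep{Bar}, and these are almost surely distinct. It follows that the running
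maximum
\[
\cA[q_k\to v]-\cA_1(v)=\max_{t_k\le u\le v}\big(\cA[q_k\to(u,2)]-\cA_1(u)\big)
\]
is constant for $v$ near $v_0$.

For rational $w>0$, the function $\cS(w,\cdot)-\cS(0,\cdot)$ is nondecreasing,
by Lemma~\ref{L:planar}(a,b). Use \eqref{E:sandwich} with any rational $x>w$:
near $v_0$ and for large $k$, its increments are at most those of the running
maximum. So it too is almost surely constant near $v_0$. By (i) and the flip,
for rational $x,y,z$ the function $\cS(\cdot,z)-\cS(\cdot,y)$ is almost surely
constant near $x$. Taking $w,w'$ close to $x$ in \eqref{E:sandwich} gives
(ii).

\medskip\noindent\textbf{Step 3: Uniqueness.}
As in \citet{DOV}, we average. If $S$ satisfies (i) and (ii), then
$S(x,x+\cdot)\eqd\cA_1\eqd\cS(0,\cdot)$. By Lemma~\ref{L:lln},
\[
S(x,y)=\E\cA_1(0)+\lim_{k\to\infty}\frac1k\sum_{j=1}^k
\big(S(x,y)-S(x,x+j)-j^2\big)
\]
in probability. For rational $x>0$ and $y$, property (ii) expresses each
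summand as a fixed function of $\cA$. Continuity and (i) then determine the
law of $S$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{L:airylpp}]
Suppose that a vector $X$ has a log-concave density with respect to the law of
a centered Gaussian vector $G$. \citet{Har} proved that
$\E F(X-\E X)\le\E F(G)$ for convex $F$. This applies to $W$ when $F$ is a
maximum of finitely many path lengths, as does the concentration bound
\eqref{E:two}. Both inequalities pass to $\cA$, with variance $2$, since
concentration gives uniform integrability. They extend to last passage values
by monotone convergence.

In particular $\ell_k(x)$ has Gaussian tails about its mean, uniformly in $k$,
and we only need to estimate the mean. Since $\E(\cA_i(u)-\cA_i(0))=-u^2$ for
every $i$, Harg\'e's inequality and \eqref{E:one} give
$\E\ell_k(x)\le\sqrt{2x}\,(2\sqrt k+C)$.

For the lower bound fix $m\ge2$, and put $N=\lfloor k/m\rfloor$, $h=x/N$ and
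$\delta=k^{-2/5}$. Split the top $Nm$ lines into $N$ blocks of $m$ lines. Let
$Y_j$ be the last passage value across block $j$ over $[0,h]$. Crossing the
blocks one after another and using stationarity gives
\[
\E\ell_k(x)\ge\sum_{j=1}^N\E Y_j-x^2.
\]
Subtract from each line its linear interpolation on $[0,h]$, and let
$\tilde Y_j\ge0$ be the last passage value across the resulting bridges. Then
$|Y_j-\tilde Y_j|$ is at most the maximum of $|\cA_i(h)-\cA_i(0)|$ over the
block. For large $k$ this has mean at most $C\sqrt{h\log m}$, by
concentration. In the same way, \eqref{E:one} shows that the mean last passage
value across $m$ independent bridges of variance $2$ on $[0,h]$ is at least
$\sqrt{2h}\,(2\sqrt m-C\sqrt{\log m})$.

Call a block good if three conditions hold: its lines and the neighbouring
lines are more than $\delta$ apart at time $0$; its lines satisfy
$|\cA_i(h)-\cA_i(0)|<\delta/4$; and the neighbouring lines oscillate by less
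than $\delta/4$ on $[0,h]$. This is determined by the data conditioned on in
(A2). For a good block, the avoidance event in (A2) contains the event that
all $m$ bridges stay within $\delta/4$ of zero. Since $\tilde Y_j\ge0$ and
$\delta/\sqrt h\to\infty$, we get, uniformly in $j$ as $k\to\infty$,
\[
\E\tilde Y_j\ge\p(\text{block $j$ is good})\,
\sqrt{2h}\,\big(2\sqrt m-C\sqrt{\log m}-o(1)\big).
\]

The expected number of bad blocks is $o(k)$. Indeed, by concentration and
chaining each line oscillates by less than $\delta/4$ on $[0,h]$ with
probability $1-o(1)$, uniformly over lines. By (A3), for large $C$ the number
of points $\cA_i(0)$ above $-Ck^{2/3}$ has mean between $2k$ and $O(k)$, and
variance at most its mean. So with probability $1-o(1)$ these points include
the top $k+1$. The expected number of pairs of them within distance $\delta$
is $O(k\cdot k^{1/3}\delta)=o(k)$.

Since $N\sqrt{2h}\sim\sqrt{2kx/m}$, we conclude that
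\[
\liminf_{k\to\infty}\frac{\E\ell_k(x)}{\sqrt{2kx}}\ge2-C\sqrt{\frac{\log m}m}.
\]
Let $m\to\infty$.
\end{proof}

\section{Two questions}

The coupling in Proposition~\ref{P:couple} is explicit, but we used it only
through compactness. \citet{DVbm} ask for a polynomial rate of convergence in
their coupling.

\begin{question}
Does the exchange of blocks give a polynomial rate in Theorem~\ref{T:main}?
\end{question}

Section~\ref{S:geometry} relies on geodesics, while Burke's theorem also holds
at positive temperature.

\begin{question}
What replaces Proposition~\ref{P:key} for the O'Connell--Yor polymer?
\end{question}

\end{document}
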